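\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Joyce structures from Hitchin systems of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Joyce structures from the Hitchin system of every simple, simply connected group on curves of genus at least two. Beyond $\SL_2$, the periods of the Hitchin system fill only a proper submanifold of the expected base, and isomonodromy provides too few flows. We show that the missing flows are determined by the formal WKB periods, and that the resulting solution of the heavenly equations converges near this submanifold. For $\SL_N$ it is the only extension of the isomonodromic flows with meromorphic Taylor coefficients. We also show that its Stokes data satisfy the support property and the wall-crossing formula.
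\end{abstract}
\maketitle

\section{Introduction}
A Joyce structure on a complex manifold $M$ is a pencil of flat, symplectic, non-linear connections on $TM$, compatible with an integral linear structure on $M$. Bridgeland \cite{B3} introduced the notion to describe the geometry that Donaldson-Thomas invariants should define on a space of stability conditions. It was recast in \cite{BS} as a complex hyper-K\"ahler metric with symmetries. The passage from the invariants to the metric goes through Riemann-Hilbert problems \cite{B1} that can rarely be solved. Outside the uncoupled case, explicit examples have come from isomonodromy instead.

The first of these was the deformed cubic oscillator \cite{BM}. Bridgeland \cite{B2} then treated holomorphic quadratic differentials on curves of genus $g\ge2$, using the isomonodromic deformations of pencils $\nabla+\Phi/\hbar$. Further metrics on the sphere were found in \cite{DM,BdM}, and Moy \cite{Moy} handled several poles of odd order by computing the twistor $2$-form from an intersection pairing. Work of Zikidis on general poles is announced in \cite{B2,BdM}. In all these cases the structure group is $\SL_2$.

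The restriction comes from a dimension count. Let $G$ be simple and simply connected. Its smooth Hitchin fibres have dimension $d=(g-1)\dim G$, so a Joyce structure should live on a manifold $M$ of dimension $2d$, with the periods as coordinates. The pairs consisting of a curve and a regular point of its Hitchin base form a manifold $M_0$ of dimension only $d+3g-3$. Unless $G=\SL_2$, there are $(g-1)(\dim G-3)$ missing directions, and as many missing flows. The problem of finding them is posed in the introduction of \cite{B2}, where the higher complex structures of Fock and Thomas \cite{FT} are suggested as a source.

We solve this problem in a neighbourhood of $M_0$. The periods immerse $M_0$ in a flat space of dimension $2d$, and we take for $M$ a tubular neighbourhood. Generic pencils $\nabla+\Phi/\hbar$ form an open subset $U$ of the torus bundle $\T=TM/\Gamma$ over $M_0$, dense in every fibre. Our results are the following.
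\begin{enumerate}
\item For every such $G$ and every $g\ge2$, a neighbourhood of $U$ in $\T$ carries a canonical holomorphic Joyce structure which restricts over $M_0$ to isomonodromy (Theorem \ref{main}).
\item Its Taylor coefficients along $M_0$ are meromorphic on the tori. For $\SL_N$ no other Joyce structure extending isomonodromy has this property (Theorem \ref{rigid}). So a meromorphic structure of the kind anticipated in \cite{B2}, if it exists, is a continuation of ours.
\item Its Stokes data satisfy the support property and the wall-crossing formula on $M$. Its twistor coordinates satisfy the corresponding Riemann-Hilbert conditions near $\hbar=0$ (Theorem \ref{stokes}).
\end{enumerate}
The structure is a germ along $U$, and we do not prove that it continues globally. Nor do we identify $M$ with a space of stability conditions, or the Stokes constants with enumerative invariants.

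The construction starts from the Voros series, the formal WKB periods of an $\hbar$-connection. The heavenly equations give a recursion that extends this series formally in the missing directions. Since the Voros series is in general divergent, the difficulty is to prove that the recursion converges. We do this by replacing each Hitchin fibre with a complex neighbourhood of its underlying real torus. By the Hodge decomposition, the directions of the Hitchin base act on this torus as an elliptic system of translations. The missing flows can then be found from a Cauchy problem. A second Cauchy problem transfers them to the space of pencils. Neither step needs a geometric interpretation of the new directions.

The recursion is that of Takasaki's hyper-K\"ahler hierarchy \cite{Ta}. Formal normal forms for such connections are studied in \cite{KS,Tu}. The plan of unfolding one direction at a time follows the construction of Frobenius manifolds by Hertling and Manin \cite{HM}. Our treatment of Stokes data is modelled on \'Ecalle-Voronin theory and uses the language of \cite{KS}.

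\subsection*{Outline}
In \S\ref{s:darboux} we describe Joyce structures by formal series. In \S\ref{s:voros} we construct the Voros series of a deformation of an integrable system, and in \S\ref{s:unfold} we prove a general unfolding theorem. It is applied to Hitchin systems in \S\ref{s:hitchin}. Uniqueness is the subject of \S\ref{s:rigid}, and Stokes data that of \S\ref{s:stokes}. The estimates are in two appendices.

\section{Joyce structures and Darboux series}\label{s:darboux}
Let $\Gamma$ be a lattice of rank $2d$, let $H=\Gamma\otimes\C$, and let $\omega$ be a non-degenerate skew form on $H$ that is rational on $\Gamma$. A manifold $M$ with a period structure is locally an open subset of $H$, with coordinate $z$. The bundle $\T=TM/\Gamma$ is locally $M\times H/\Gamma$, with fibre coordinate $\theta$. The conventions of \cite{B2} are recovered by rescaling $\omega$ and multiplying $z,\theta$ by $2\pi i$.

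We regard tangent vectors to $M$ as elements of $H$, and vertical vector fields on $\T$ as $H$-valued functions. For a tangent vector $v$, let $\partial_v$ be its lift with $\theta$ constant, and let $\delta_v$ be the $\theta$-derivative in the direction $v$. We consider families
\begin{equation}\label{D}
D_v=\hbar\,\partial_v+\delta_v+\hbar A_v,
\end{equation}
where $A_v$ is vertical and linear in $v$. Let $E$ generate the scaling $(z,\theta,\hbar)\mapsto(\lambda z,\theta,\lambda\hbar)$, and put $\iota(z,\theta,\hbar)=(z,-\theta,-\hbar)$. The family is \emph{equivariant} if its span is preserved by $E$ and $\iota$.

\begin{defn}[Joyce structure {\cite[\S2]{B2}}]
A Joyce structure on an $\iota$-invariant open set $X\subset\T$ is an equivariant family \eqref{D}, with $A$ holomorphic and independent of $\hbar$, with the following property. For $\hbar\ne0$ the distribution $L(\hbar)=\operatorname{span}\{D_v\}$ is integrable, and its parallel transport preserves $\omega$ on the fibres.
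\end{defn}

The $2$-form $\Omega$ with kernel $L(\hbar)$ that restricts to $\omega$ on the fibres is then closed and quadratic in $\hbar^{-1}$. It is the twistor form of a complex hyper-K\"ahler metric on $X$, with the symmetries listed in \cite{BS} and \cite[\S3]{Moy}.

For an $H$-valued function $\zeta$ we write $\zeta^*\omega=\frac12\omega_{ab}\,d\zeta^a\wedge d\zeta^b$. The exterior derivative never acts on $\hbar$.

\begin{defn}[Darboux series]
Let $M_1\subset M$ be a submanifold. A Darboux series on an open subset of $\T|_{M_1}$ is a formal series
\begin{equation}\label{zeta}
\zeta=z-\hbar\theta+\sum_{k\ge2}\hbar^k\zeta_k(z,\theta),
\end{equation}
with holomorphic $H$-valued coefficients $\zeta_k$, such that $\zeta^*\omega$ has degree at most two in $\hbar$. A series \eqref{zeta} is equivariant if $E\zeta=\zeta=\iota^*\zeta$.
\end{defn}

\begin{lemma}\label{pencil}
A Darboux series satisfies $D_v\zeta=0$ for $v\in TM_1$, where $A_v=\delta_v\zeta_2$. That is,
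\begin{equation}\label{rec}
\partial_v\zeta_k=-\delta_v\zeta_{k+1}-(\delta_v\zeta_2)\cdot\partial_\theta\zeta_k\qquad(k\ge2).
\end{equation}
If $M_1$ is open and $\zeta$ is equivariant, this is a Joyce structure with $\Omega=\hbar^{-2}\zeta^*\omega$.
\end{lemma}
\begin{proof}
We have $\partial_\theta\zeta=-\hbar(1+O(\hbar))$. So there is a unique formal $A_v=\delta_v\zeta_2+O(\hbar)$ with $D_v\zeta=0$. Then
\[
\zeta^*\omega=\tfrac12\sigma_{ab}\,\alpha^a\wedge\alpha^b,\qquad\alpha=\hbar\,d\theta-dz-\hbar A,\qquad\sigma=\omega+O(\hbar).
\]
The purely vertical part is $\hbar^2\sigma$, so the bound on the degree gives $\sigma=\omega$. The mixed part is then $-\hbar\,\omega(d\theta,dz+\hbar A)$, so $A$ is independent of $\hbar$. Thus $\hbar^{-2}\zeta^*\omega$ is a closed holomorphic form with kernel $L(\hbar)$ that restricts to $\omega$ on the fibres. The last assertion follows.
\end{proof}

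\begin{lemma}[Uniqueness]\label{unique}
Let $M_1\subset M_2$. Two Darboux series over $M_2$ that agree over $M_1$ agree near $\T|_{M_1}$.
\end{lemma}
\begin{proof}
Suppose the differences of all the coefficients vanish to order $m\ge1$ along $\T|_{M_1}$. By \eqref{rec}, so do their derivatives along $M_2$. Hence the differences vanish to order $m+1$.
\end{proof}

\begin{lemma}[Propagation]\label{propagate}
Let $e\in H$ be transverse to $M_1$ and let $M_2=\{z+se:z\in M_1\}$. Suppose a series \eqref{zeta} over $M_2$ is annihilated by $\delta_e+\hbar Y$, where $Y-\partial_s$ is vertical and independent of $\hbar$. If its restriction to $s=0$ is a Darboux series, then it is a Darboux series near $s=0$.
\end{lemma}
\begin{proof}
Write $\zeta^*\omega=\sum\hbar^k\beta_k$. This form is closed and annihilates $\delta_e+\hbar Y$, so
\[
\beta_k(Y,\cdot)=-\beta_{k+1}(\delta_e,\cdot),\qquad\mathcal L_Y\beta_k=-\mathcal L_{\delta_e}\beta_{k+1}.
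\]
For $k\ge3$ the pullback of $\beta_k$ to $\{s=0\}$ is zero. As $\delta_e$ is tangent to this hypersurface and $Y$ is transverse, the first equation gives $\beta_k=O(s)$. If $\beta_k=O(s^m)$ for all $k\ge3$, the second equation gives $\beta_k=O(s^{m+1})$.
\end{proof}

\section{Deformations of integrable systems and the Voros series}\label{s:voros}
We isolate the properties of the moduli space of $\hbar$-connections that will be used.

\begin{defn}[Conic deformation]\label{conic}
A conic deformation is a submersion of complex manifolds $\hbar:\N\to\C$, with a relative holomorphic symplectic form $\varpi$ on its $2d$-dimensional fibres, and the following further data.
\begin{enumerate}
\item A proper Lagrangian submersion $h:\N_0\to B$ with connected fibres and a section. Its fibres $J_b$ are thus complex tori.
\item A holomorphic vector field $E$ with $E\hbar=\hbar$ and $\mathcal L_E\varpi=\varpi$, whose projection to $B$ has no zeros.
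\item An involution $\iota$ commuting with $E$, with $\iota^*\hbar=-\hbar$, acting on each $J_b$ as $-1$.
\end{enumerate}
Put $\Gamma=H_1(J_b,\mathbb Z)$. Move the $2$-torus spanned by $\gamma,\gamma'\in\Gamma$ into the fibre $\N_\hbar$. By \textup{(2)} the period of $\varpi$ over it has the form $\hbar\,\omega(\gamma,\gamma')$. We require $\omega$ to be non-degenerate and rational.
\end{defn}

We work near a point $b_0\in B$, and shrink neighbourhoods without comment. Write $J_b=H/(F_b+\Gamma)$, so that $F_b\oplus\bar F_b=H$. Let $\pi:B\times H/\Gamma\to\N_0$ be the projection. Define the periods $z:B\to H$ by
\[
\omega(z,\gamma)=-\oint_\gamma\varpi_0(E,\cdot).
\]
They satisfy $Ez=z$. The integrand is a primitive of $\varpi_0$, so for $a\in T_bB$ with any lift $\tilde a$,
\begin{equation}\label{dz}
\omega(dz(a),u)=-\varpi_0(\tilde a,\pi_*\delta_u)\qquad(u\in H).
\end{equation}

Fix a basis of $\Gamma$. Give $H$ the maximum norm and $\Gamma^\vee$ the dual norm. The domain
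\[
\A_\rho=\{\theta\in H:|\operatorname{Im}\theta|<\rho\}/\Gamma
\]
is a Stein neighbourhood of the real torus, and $\pi$ maps the real torus bijectively onto $J_b$. Functions on $\A_\rho$ have expansions $u=\sum u_ke^{2\pi ik(\theta)}$ with $k\in\Gamma^\vee$. We write $\langle u\rangle=u_0$.

Let $v_1,\dots,v_d$ be a holomorphic frame of $F$. A non-zero real covector cannot vanish on $F_{b_0}$. Hence the symbols
\[
R_j(k)=\frac{\overline{k(v_j(b_0))}}{2\pi i\sum_l\overline{k(v_l(b_0))}\,k(v_l(b))},\qquad R_j(0)=0,
\]
are holomorphic in $b$ near $b_0$ and uniformly $O(1/|k|)$. The corresponding Fourier multipliers satisfy $\sum_jR_j\delta_{v_j}u=u-\langle u\rangle$. So for any further vectors $v_{d+1},\dots,v_r$ and any functions $u_1,\dots,u_r$,
\begin{equation}\label{elliptic}
u_j-\langle u_j\rangle-\delta_{v_j}\sum_{i\le d}R_iu_i=\sum_{i\le d}R_i(\delta_{v_i}u_j-\delta_{v_j}u_i).
\end{equation}

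\begin{defn}[Model]
Let $M_1\subset H$ be a submanifold tangent to $E$ and containing $z(B)$. A model over $M_1$ is an equivariant, integrable family \eqref{D} with $A$ holomorphic on $M_1\times\A_\rho\times\{|\hbar|<\epsilon\}$.
\end{defn}

In a model $A$ may depend on $\hbar$, but it must be regular on the whole real torus. For coordinates $w_j$ on $M_1$ we put $v_j=\partial z/\partial w_j$ and write $D_j,A_j,\partial_j$. Integrability is the vanishing of
\begin{equation}\label{curv}
K_{ij}=\hbar^{-1}[D_i,D_j]=\delta_{v_i}A_j-\delta_{v_j}A_i+\hbar\big(\partial_iA_j-\partial_jA_i+[A_i,A_j]\big).
\end{equation}

\begin{prop}\label{model}
The map $dz$ identifies $TB$ with $F$. There is an equivariant submersion $\Psi:B\times\A_\rho\times\{|\hbar|<\epsilon\}\to\N$ over $\C$, equal to $\pi$ at $\hbar=0$, such that $\ker d\Psi$ is spanned by a model over $B$.
\end{prop}
\begin{proof}
Choose coordinates on $B$ with $E=\partial_1$, and put $W=\{w_1=0\}\times\A_\rho$. The graph of $\pi$ is a Stein submanifold of $W\times\N$. It therefore has a Stein neighbourhood \cite{Siu}, which we may take to be $\iota$-invariant. By Cartan's Theorem B, there is a vector field there which is tangent to $\N$ and lifts $\partial/\partial\hbar$. After averaging, it is odd under $\iota$. Its flow defines $\Psi$ on $W$, and we extend $\Psi$ by the flow of $E$.

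The kernel of $d\Psi$ is that of $\Psi^*\varpi=\pi^*\varpi_0+\hbar\alpha+O(\hbar^2)$. For each section $v$ of $F$ it contains a field $\delta_v+\hbar Y_v+O(\hbar^2)$. Let $a_v\in TB$ be the base component of $Y_v$. Contracting with $\delta_u$ and using \eqref{dz} gives
\[
\alpha(\delta_v,\delta_u)=\omega(dz(a_v),u).
\]
On the fibres $\alpha$ is closed with periods $\omega$, so the mean of the left side is $\omega(v,u)$. Thus $dz\langle a_v\rangle=v$, which proves the first assertion. From now on take $v_j=\partial z/\partial w_j$.

Integrability of the kernel gives $\delta_{v_i}a_{v_j}=\delta_{v_j}a_{v_i}$. By \eqref{elliptic}, $a_{v_j}=\partial_j+\delta_{v_j}Y$ with $Y=\sum R_ia_{v_i}$. Precompose $\Psi$ with the equivariant map $(w,\theta)\mapsto(w+\hbar Y,\theta)$. This makes $a_{v_j}=\partial_j$, and the kernel then has a unique basis of the form \eqref{D}.
\end{proof}

\begin{lemma}\label{formal}
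A model has a unique equivariant formal first integral \eqref{zeta} with the $\zeta_k$ holomorphic on $M_1\times\A_\rho$. Every formal first integral that is single-valued on $M_1\times\A_\rho$ is constant.
\end{lemma}
\begin{proof}
Suppose that, after an equivariant change $\theta\mapsto\theta+O(\hbar)$, we have $A=\hbar^mA'+O(\hbar^{m+1})$. The leading term of \eqref{curv}, together with \eqref{elliptic}, gives $A'_j=\langle A'_j\rangle+\delta_{v_j}Y$ with $Y=\sum R_iA_i'$. Replacing $\theta$ by $\theta-\hbar^{m+1}Y$ makes $A'$ independent of $\theta$.

If $m$ is even, $A'$ now vanishes because $\iota^*A=-A$. If $m$ is odd, the mean of the next term of \eqref{curv} shows that $A'$ is a closed $1$-form on $M_1$. It has weight $-m$, so $A'=df$ with $f=-A'(E)/m$. Replacing $\theta$ by $\theta-\hbar^mf$ removes it.

In the limit we obtain $\xi=\theta+O(\hbar)$ with $D_j\xi=v_j$, and we set $\zeta=z-\hbar\xi$.

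Let $f_0+\hbar f_1+\cdots$ be a single-valued first integral. Then $\delta_{v_j}f_0=0$, so $f_0$ is independent of $\theta$. The mean of the equation at the next order gives $\partial_jf_0=0$. Subtracting $f_0$ and repeating proves the second assertion. Uniqueness follows, since a constant of weight one is a multiple of $\hbar$.
\end{proof}

A \emph{formal function} on $\N$ is a function on the formal neighbourhood of $\N_0$. We allow functions defined on the universal cover of the tori.

\begin{cor}[Voros series]\label{voros}
There is a unique $H$-valued formal function $\zeta$ on $\N$ with monodromy $\zeta\mapsto\zeta-\hbar\gamma$ around each $\gamma\in\Gamma$, and with $E\zeta=\zeta=\iota^*\zeta$. Moreover:
\begin{enumerate}
\item single-valued formal functions near $J_b$ are constant;
\item along a section of $\N\to\C$ through $\pi(b,\theta_0)$ we have $\zeta=z(b)-\hbar\theta+O(\hbar^2)$, with $\theta\in\theta_0+F_b$;
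\item $\zeta^*\omega=\hbar\varpi$.
\end{enumerate}
\end{cor}
\begin{proof}
The map from $\{|\operatorname{Im}\theta|<\rho\}$ to $H/F_b$ is onto with convex fibres. Hence the series of Lemma \ref{formal} descends along $\Psi$. The same lemma gives (1). By (1), two solutions differ by an $\iota$-invariant constant of weight one, which is zero.

Two sections through one point differ to first order by a vector tangent to $\N_0$, on which $dz$ takes values in $F_b$. This gives (2).

After inverting $\hbar$, the $d\zeta^a$ form a relative coframe. The coefficients of $\hbar\varpi$ in this coframe are single-valued, hence constant. Comparing periods over $2$-tori gives (3).
\end{proof}

All these constructions depend holomorphically on any auxiliary parameters.

\section{The unfolding theorem}\label{s:unfold}
Choose $e_{d+1},\dots,e_{2d}\in H$ spanning a complement to $F_{b_0}$. Let $M_r$ consist of the points
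\[
z(w_1,\dots,w_d)+\sum_{d<j\le r}w_je_j.
\]
Thus $M_d=z(B)$ and $M_{2d}$ is open in $H$. When passing from $M_r$ to $M_{r+1}$ we write $s=w_{r+1}$ and $e=e_{r+1}$. A superscript $0$ denotes the value at $\hbar=0$.

\begin{prop}\label{extend}
A model over $B$ extends to a model over a neighbourhood of $z(b_0)$ in $H$.
\end{prop}
\begin{proof}
Given a model over $M_r$, we solve
\begin{equation}\label{CK1}
\partial_sA_j=\partial_jA_s-[A_s,A_j]-\hbar^{-1}\delta_e(A_j-A_j^0),\qquad A_s:=\delta_e\sum_{i\le d}R_iA_i^0,
\end{equation}
for $j\le r$, with the given values at $s=0$. The operators $\delta_eR_i$ have order zero, so this is a quasilinear system of first order. By Appendix \ref{a:CK} it has a holomorphic solution for small $s$, on a smaller $\A_\rho$. The system is invariant under $E$ and $\iota$, so the solution is equivariant.

It remains to check integrability. By \eqref{CK1} and \eqref{elliptic},
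\[
K_{sj}=\delta_eA_j^0-\delta_{v_j}A_s=\delta_e\sum_{i\le d}R_iK^0_{ij}.
\]
The Jacobi identity reads
\[
\hbar\,\partial_sK_{ij}+[\delta_e+\hbar A_s,K_{ij}]=[D_i,K_{sj}]-[D_j,K_{si}].
\]
The $K_{ij}$ with $i,j\le r$ vanish at $s=0$. If they are $O(s^m)$, then so are the $K_{sj}$, and hence so are the $\partial_sK_{ij}$. Therefore all these fields vanish identically.
\end{proof}

\begin{defn}[Family of pencils]
A family of pencils in $\N$ is an $\iota$-invariant open set $U\subset B\times H/\Gamma$ with an equivariant holomorphic map $m:U\times\C\to\N$ over $\C$. We require that $m=\pi$ at $\hbar=0$, that $m^*\zeta=z-\hbar\theta+O(\hbar^2)$, and that $m^*\varpi$ has degree at most one in $\hbar$.
\end{defn}

By Corollary \ref{voros}(3), $m^*\zeta$ is then an equivariant Darboux series over $B$.

\begin{thm}[Unfolding]\label{unfold}
For any family of pencils in a conic deformation, $m^*\zeta$ extends to a Darboux series on a neighbourhood of $U$ in $H\times H/\Gamma$, locally over $B$. The germ of the extension is unique and equivariant, so it defines a Joyce structure.
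\end{thm}
\begin{proof}
Fix $x_0\in U$ over $b_0$, and a real $\theta_0$ with $\pi(b_0,\theta_0)=\pi(x_0)$.

\emph{Step 1: separating the divergence.} Extend the model of Proposition \ref{model} by Proposition \ref{extend}. Let $\zeta^{\rm mod}$ be the formal first integral of the extension. Over $B$ it equals $\Psi^*\zeta$.

At $\hbar=0$ the $D_j$ now span all the vertical directions. By the Frobenius theorem there is a \emph{holomorphic} first integral $\eta$ near $(z(b_0),\theta_0,0)$ that equals $z$ on $\{\theta=\theta_0\}$. Put $\chi(z,\hbar)=\zeta^{\rm mod}(z,\theta_0,\hbar)$. Then
\begin{equation}\label{factor}
\zeta^{\rm mod}=\chi(\eta,\hbar),
\end{equation}
since both sides are formal first integrals and they agree on $\{\theta=\theta_0\}$. The series $\chi$ may diverge, but its coefficients are holomorphic on a fixed neighbourhood of $z(b_0)$ in $H$.

Compose $\eta$ with the truncation of $\chi$ at order $\hbar^2$, and precompose $\chi$ with the inverse of this truncation. Then \eqref{factor} still holds, and $\chi=z+O(\hbar^3)$.

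Over $B$, the function $\eta$ is constant on the fibres of $\Psi$, so it descends to a neighbourhood of $\pi(x_0)$ in $\N$. Pulling back by $m$, and keeping the name $\eta$, we obtain
\[
m^*\zeta=\chi(\eta,\hbar),\qquad\eta=z-\hbar\theta+\hbar^2u,
\]
with $u$ holomorphic near $(x_0,0)$.

\emph{Step 2: extension.} Suppose $u$ has been extended over $M_r$ so that $\chi(\eta,\hbar)$ is a Darboux series. By Appendix \ref{a:CK} it extends holomorphically over $M_{r+1}$ as the solution of
\begin{equation}\label{CK2}
\partial_su=-\hbar^{-1}\delta_e(u-u^0)-(\delta_eu^0)\cdot\partial_\theta u.
\end{equation}
This equation says that $\eta$ is annihilated by $\delta_e+\hbar Y$, where $Y=\partial_s+(\delta_eu^0)\cdot\partial_\theta$. The same field annihilates $\chi(\eta,\hbar)$, which is therefore a Darboux series by Lemma \ref{propagate}. After $d$ steps we have a Darboux series whose coefficients are holomorphic on one neighbourhood of $x_0$ in $H\times H/\Gamma$.

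\emph{Step 3: gluing.} Fix a smooth tubular neighbourhood of $U$. Take the domains of the local extensions to be unions of normal discs over open subsets of $U$. Every component of an overlap then meets $U$, so the extensions agree by Lemma \ref{unique}. The series $\iota^*\zeta$ and $\lambda^{-1}\zeta(\lambda z,\theta,\lambda\hbar)$, for $\lambda$ near $1$, also extend $m^*\zeta$. The same lemma therefore gives equivariance, and Lemma \ref{pencil} applies.
\end{proof}

\section{The Joyce structure of a Hitchin system}\label{s:hitchin}
Let $G$ be simple and simply connected, let $g\ge2$, and put $d=(g-1)\dim G$. Let $S$ be Teichm\"uller space, and fix a theta characteristic on the universal curve. Let $M_0\to S$ be the family of Hitchin bases with the discriminant removed. Its fibre $B_t$ parametrises the smooth cameral covers of $C_t$.

Consider triples $(t,P,\mathcal D)$, where $P$ is a principal $G$-bundle on $C_t$ and $\mathcal D$ is an $\hbar$-connection on it. We take the \emph{regularly stable} ones: those that are stable and whose automorphism group is the centre. Remove the Higgs bundles lying over the discriminant, and call the resulting moduli space $\N_S$. We use the following standard facts.
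\begin{enumerate}
\item[(a)] $\N_S\to S\times\C$ is a submersion, and Serre duality defines a relative symplectic form $\varpi$ on it \cite{Fa,Si}. For $\hbar\neq0$, let $\Omega$ be the pullback of the Atiyah-Bott form under the monodromy of $\mathcal D/\hbar$. Then $\varpi=\hbar\Omega$ on the fibres over $S$.
\item[(b)] Over $B_t$ the Hitchin map $h$ is a proper Lagrangian submersion. Its fibres are connected and consist of regularly stable Higgs bundles \cite{H1,Fa,DP}.
\item[(c)] The class of the Atiyah-Bott form is a non-zero multiple of the Chern class of the determinant line bundle \cite{AB}. This bundle is defined for all $\hbar$ and is ample on the Hitchin fibres \cite{Fa}.
\item[(d)] There is an involution $\sigma$ of $G$ such that $(P,\Phi)\mapsto(\sigma P,-\sigma\Phi)$ preserves $h$ and fixes the Hitchin section pointwise \cite{H2}.
\item[(e)] A general $G$-bundle is regularly stable and has no non-zero nilpotent Higgs field \cite{Fa,Gi}.
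\end{enumerate}

\begin{lemma}
After rescaling the invariant form on the Lie algebra, each fibre $\N_t$ of $\N_S\to S$ is a conic deformation.
\end{lemma}
\begin{proof}
Use the Hitchin section, and let $E$ generate the scaling of $(\mathcal D,\hbar)$. Its projection has no zeros because $0\notin B_t$. Put $\iota(P,\mathcal D,\hbar)=(\sigma P,-\sigma\mathcal D,-\hbar)$. This map preserves $h$ and reverses $\varpi$, so it reverses the Hitchin flows. As it fixes the section, it acts on $J_b$ as $-1$. The condition on $\omega$ follows from (c).
\end{proof}

We thus have periods $z$ on $M_0$ and a Voros series $\zeta$ on $\N_S$.

\begin{prop}\label{iso}
We have $\zeta^*\omega=\hbar^2\Omega$ on $\N_S$, and $z$ is an immersion of $M_0$.
\end{prop}
\begin{proof}
Let $\tau$ be a local vector field on $S$. Multiplied by $\hbar$, its isomonodromic lift extends across $\hbar=0$ to a holomorphic field $V_\tau$ on $\N_S$ \cite{Si,BZF}. Indeed, contracting $\mathcal D$ with a Kodaira-Spencer cocycle for $\tau$ gives a cocycle of infinitesimal automorphisms of $(P,\mathcal D)$ lying over $\hbar\tau$. At $\hbar=0$ this is the Hamiltonian field of the pairing of $\tau$ with the quadratic invariant of $\Phi$. That function is a linear coordinate on the Hitchin base, so $V_\tau|_{\hbar=0}$ is a non-zero translation of each $J_b$ when $\tau\ne0$.

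The formal function $V_\tau\zeta$ is single-valued, so it is constant on $\N_t$ by Corollary \ref{voros}(1). It has weight two, so it is a multiple of $\hbar^2$. It is also odd under $\iota$. Hence $V_\tau\zeta=0$.

The forms $\zeta^*\omega$ and $\hbar^2\Omega$ therefore both annihilate the $V_\tau$. They agree on the fibres over $S$ by Corollary \ref{voros}(3), so they are equal.

Now take the coefficient of $\hbar$ in $V_\tau\zeta=0$, modulo $F$. By Corollary \ref{voros}(2), for any lift $\tilde\tau$ of $\tau$ to $M_0$, the class of $dz(\tilde\tau)$ in $H/F$ is the translation $V_\tau|_{\hbar=0}$. This is non-zero for $\tau\neq0$. Since $dz$ is injective on $TB_t$, it is injective.
\end{proof}

Choose a smooth complement to $dz(TM_0)$ in $H$. The map $(b,\nu)\mapsto z(b)+\nu$ is a local diffeomorphism near the zero section. It makes a neighbourhood $M$ of the zero section into a complex manifold with a period structure. The germ of $M$ along $M_0$ is independent of the choice.

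Let $U$ be the space of quadruples $(t,P,\nabla,\Phi)$, where $P$ is regularly stable, $\nabla$ is a connection on $P$, and $\Phi$ is a Higgs field with $h(\Phi)\in B_t$. We require in addition that the derivative of $h$ along $H^0(\ad P\otimes K_{C_t})$ be invertible at $\Phi$. Put
\[
m(t,P,\nabla,\Phi;\hbar)=(t,P,\hbar\nabla+\Phi),
\]
and define $\theta\in H/\Gamma$ by $m^*\zeta=z-\hbar\theta+O(\hbar^2)$.

\begin{prop}\label{U}
The map $(z,\theta)$ identifies $U$ with an open subset of $\T|_{M_0}$ that is dense in every fibre. The series $m^*\zeta$ is a Darboux series over $M_0$. For each $t$, the map $m$ is a family of pencils in $\N_t$.
\end{prop}
\begin{proof}
For a bundle as in (e), $h$ is a finite map from $H^0(\ad P\otimes K_{C_t})$ onto the Hitchin base. So each $J_b$ dominates the $d$-dimensional moduli space of bundles, and is \'etale over it on a non-empty Zariski-open set. This set is the image of $U$ in $J_b$, because every stable $G$-bundle admits a connection.

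By Corollary \ref{voros}(2), $\pi(z,\theta)=(P,\Phi)$. Adding $\psi$ to $\nabla$ changes $\theta$ by $-dz(dh(\psi))$. So the connections on $P$ are mapped isomorphically onto the fibre of $\pi$. This proves the first assertion.

Locally on $U$, trivialise the curves and bundles smoothly. The connection $\nabla+\Phi/\hbar$ becomes a form $\mathfrak a$ on a fixed surface, of degree one in $\hbar^{-1}$. Then $m^*\Omega$ is obtained by pairing two variations of $\mathfrak a$ and integrating, so it is quadratic in $\hbar^{-1}$. By Proposition \ref{iso}, $m^*\zeta$ is a Darboux series, and $m^*\varpi$ has degree at most one for fixed $t$.

Finally, $m$ is equivariant for the scaling of $\Phi$ and for $(P,\nabla,\Phi)\mapsto(\sigma P,\sigma\nabla,-\sigma\Phi)$. By the equivariance of $\zeta$, these act on $(z,\theta)$ as $E$ and $\iota$.
\end{proof}

\begin{thm}[Joyce structure on $M$]\label{main}
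Let $G$ be simple and simply connected, and let $g\ge2$. The Voros series extends uniquely to a Darboux series on a neighbourhood $X$ of $U$ in $\T$. This series defines a Joyce structure, and hence a complex hyper-K\"ahler metric of dimension $4(g-1)\dim G$. Over $M_0$, the distribution $L(\hbar)\cap TU$ consists of the isomonodromic deformations of $\nabla+\Phi/\hbar$, and the twistor form restricts to the Atiyah-Bott form.
\end{thm}
\begin{proof}
Near a point of $U$ over $B_t$, Theorem \ref{unfold} extends the Voros series from $B_t$ to $M$. The restriction of this extension to $M_0$ and the series of Proposition \ref{U} are Darboux series that agree over $B_t$. By Lemma \ref{unique} they are equal. The local extensions therefore glue along $U$, as in Step 3 above, and we replace the domain by its largest $\iota$-invariant subset.

By Proposition \ref{iso}, the twistor form restricts on $U$ to $m^*\Omega$. This form has rank $2d$ and is pulled back from the character variety, which has dimension $2d$. Its kernel is therefore that of the derivative of the monodromy map.
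\end{proof}

For $G=\SL_2$ we have $M=M_0$, and we recover the isomonodromic pencil of \cite{B2}.

\section{Meromorphic coefficients and rigidity}\label{s:rigid}
The structure can also be characterised without the Voros series. Take coordinates $w_j$ on $M_0$, and write the points of $M$ as $z(w)+\sum s_ae_a$ with constant vectors $e_a$. By \emph{Taylor coefficients} we mean those in the variables $s_a$.

\begin{thm}[Rigidity]\label{rigid}
The Taylor coefficients of the connection $A$ of Theorem \ref{main} extend meromorphically to each fibre of $\T|_{M_0}$.

Suppose that the monodromy of the Hitchin fibration on $\Gamma\otimes\mathbb Q$ is irreducible, as it is for $G=\SL_N$. Then any Joyce structure near $U$ that restricts to isomonodromy over $M_0$, and has meromorphic Taylor coefficients, agrees with this one near $U$.
\end{thm}
\begin{proof}
By \eqref{rec}, the Taylor coefficients are polynomials in the $\theta$-derivatives of the $\zeta_k$ over $M_0$. So we must show that these functions are meromorphic.

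Fix $y\in J_b$ and algebraic local coordinates on $\N_t$ at $y$. Each coefficient of $m^*\zeta$ is a polynomial in the $\hbar$-derivatives of $m$ at $0$, with coefficients holomorphic near $y$. The fibre of $U$ over $b$ is an algebraic affine bundle over a Zariski-open subset of $J_b$, and $m$ is algebraic. Choose a rational section $\nabla_0$, and take $\psi=-dz(dh(\nabla-\nabla_0))\in F_b$ as fibre coordinate. The derivatives of $m$ are polynomial in $\psi$ with coefficients rational on $J_b$. In particular $\theta-\psi$ is a meromorphic function on $J_b$ near $y$. Hence each $\zeta_k$ is meromorphic on the preimage under $\pi$ of a neighbourhood of $y$.

Now assume irreducibility. We claim that for very general $b\in B_t$, no proper subtorus of $J_b$ has Lie algebra containing $T_bM_0/F_b$. For a rational subspace of $H$, the condition of defining a subtorus whose Lie algebra contains $T_bM_0/F_b$ is analytic on the universal cover of $B_t$. At a very general point, the subspaces satisfying it are those that satisfy it identically. The smallest of them is non-zero and invariant under monodromy, so it is $H$.

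Let $A'$ be a second structure and put $Q=A-A'$. Its components $Q_j$ along $M_0$ vanish at $s=0$. Suppose that $Q=O(s^m)$ for some $m\ge0$. For a Joyce structure the two terms of \eqref{curv} vanish separately. The second term gives $\partial_aQ_j=O(s^m)$, so $Q_j=O(s^{m+1})$. The first then gives
\[
\delta_{v_j}Q_a=\delta_{e_a}Q_j=O(s^{m+1}).
\]
So the Taylor coefficients of $Q_a$ of order $m$ are meromorphic functions invariant under translation by $T_bM_0$. They descend to $J_b$, and by the claim they are constant for very general $b$. They are odd in $\theta$, so they vanish there, and by continuity everywhere. Thus $Q=O(s^{m+1})$, and so $Q=0$.

For $\SL_N$, the monodromy group is generated by transvections in a single orbit of vanishing cycles, which span the lattice \cite{Ba}. As $\omega$ is non-degenerate, this implies irreducibility.
\end{proof}

\section{Stokes data and wall-crossing}\label{s:stokes}
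For $k\in\Gamma^\vee$ and $y\in H$ put $Z_y(k)=2\pi i\,k(y)$ and $x_k(y)=e^{-Z_y(k)}$. We work near a point of $M_0$. Let $\mathcal C$ be the complex cone over a small ball in a hyperplane through that point, transverse to $E$. The formal maps
\[
\hat f(y)=y+f_0+\sum_{j\ge1}f_j(y),
\]
with $f_0\in H$ and $f_j$ holomorphic on $\mathcal C$ of degree $-j$, form a group. Call two of them \emph{equivalent} if they differ on the right by a map whose series converges for large $y$.

For fixed $\theta$, the series $\zeta(z,\theta,\hbar)/\hbar$ of the Joyce structure is such a map of $y=z/\hbar$. So is $\zeta^{\rm mod}(z,\theta,\hbar)/\hbar$. The series of the model at different $\theta$ are equivalent, since they differ by parallel transport. The series of the Joyce structure are equivalent to them, since the proof of Theorem \ref{unfold} writes $\zeta=\chi(\eta,\hbar)$ with $\eta$ convergent.

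Let $\hat f$ be in this equivalence class. Comparing $\theta$ and $\theta+\gamma$ in the model shows that
\[
T_\gamma=\hat f^{-1}\circ(\hat f-\gamma)
\]
converges. The $2$-form $\hat f^*\omega$ also converges, because $\zeta$ is a Darboux series.

For $p\in\mathcal C$ with $|p|$ in a fixed compact range, and a small $\epsilon>0$, consider the open convex cone
\[
\mathcal K(p)=\{\lambda p+y':|y'|<\epsilon\re\lambda\}\subset\mathcal C.
\]
Call $p$ \emph{generic} if no $Z_p(k)$ is real and positive. A function is \emph{small} in an open convex cone $\mathcal K$ if it is holomorphic on a translate of $\mathcal K$, and tends to zero uniformly on $ty+\mathcal K$ as $t\to\infty$ for $y\in\mathcal K$.

\begin{lemma}\label{fourier}
A $\Gamma$-periodic function $u$ that is small in $\mathcal K$ is a convergent sum $\sum a_kx_k$ on a translate of $\mathcal K$. If $a_k\neq0$, then $\re Z_y(k)>0$ for all $y\in\mathcal K$. In particular, $u=0$ if $\mathcal K=\mathcal K(p)$ with $p$ generic.
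\end{lemma}
\begin{proof}
The coefficient $a_k$ is the mean of $u/x_k$ over any translate of a real fundamental domain. If $\re Z_y(k)\le0$ for some $y\in\mathcal K$, move that translate to infinity in the direction $y$. This gives $a_k=0$. Positivity on $\mathcal K(p)$ forces $Z_p(k)\in\R_{>0}$.
\end{proof}

\begin{prop}\label{sum}
For generic $p$ there is a unique map $f^p$ such that $f^p-y-f_0$ is small in $\mathcal K(p)$ and $f^p\circ T_\gamma=f^p-\gamma$. It is asymptotic to $\hat f$ in closed subcones, and $(f^p)^*\omega=\hat f^*\omega$. The transition maps $g_{pq}=f^p\circ(f^q)^{-1}$ depend only on the equivalence class of $\hat f$.
\end{prop}
\begin{proof}
By the Cauchy estimates, any such map has an inverse that is a translation up to a small term. Two such maps therefore differ on the left by $\mathrm{id}+u$, with $u$ periodic and small. Lemma \ref{fourier} gives uniqueness.

For the model, existence and the asymptotic expansion are proved in Appendix \ref{a:sum}. If $\hat f$ is replaced by $\hat f\circ\phi$ with $\phi$ convergent, then $f^p\circ\phi$ has the required properties. This gives existence in general, and the last assertion.

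The convergent form $\hat f^*\omega$ is invariant under $T_\gamma$, because it is so formally. Hence $f^p_*(\hat f^*\omega)-\omega$ is periodic and small, so it vanishes.
\end{proof}

Call a ray in $\C^*$ generic for $z$ if it contains no $Z_z(k)$. Given numbers $c_z(k)$, let $S_z(\ell)$ be the formal time-one flow of the Hamiltonian $\sum_{Z_z(k)\in\ell}c_z(k)x_k$. For an acute sector $\Delta$, let $S_z(\Delta)$ be the clockwise product over the rays $\ell\subset\Delta$.

\begin{thm}[Stokes data]\label{stokes}
After shrinking $M$ and $X$, there are complex numbers $c_z(k)=c_z(-k)$, for $z\in M$ and $0\neq k\in\Gamma^\vee$, with the following properties.
\begin{enumerate}
\item \textup{(Support)} Locally in $z$ there is an $\epsilon>0$ such that $c_z(k)\ne0$ implies $|Z_z(k)|\ge\epsilon|k|$.
\item \textup{(Wall-crossing)} If the boundary rays of $\Delta$ are generic for $z_0$, then each coefficient of $S_z(\Delta)$ is constant near $z_0$.
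\item \textup{(Asymptotics)} Let $(z,\theta)\in X$ and let $r$ be generic for $z$. There are functions $X^r_k(\hbar)$, multiplicative in $k$ and holomorphic on a disc centred on $r$ with $0$ on its boundary, such that
\[
\log X_k^r\sim-2\pi i\,k(\zeta)/\hbar=-Z_z(k)/\hbar+2\pi i\,k(\theta)+O(\hbar)
\]
in closed subsectors. For fixed $\hbar$, their logarithms extend to Darboux coordinates on the local leaf space of $L(\hbar)$.
\item \textup{(Jumps)} If generic rays $r,r'$ bound $\Delta$ in clockwise order, then $S_z(\Delta)$ converges and takes $X^{r'}$ to $X^r$.
\end{enumerate}
\end{thm}
\begin{proof}
For $r=\R_{>0}e^{i\varphi}$ put $p=e^{-i\varphi}z$ and $X^r_k=x_k(f^p(z/\hbar))$. This is defined when $\re(e^{i\varphi}/\hbar)$ is large. The slice on which $\theta$ is constant is a local leaf space, with symplectic form $\hat f^*\omega$. So (3) follows from Proposition \ref{sum}.

Let $p,p'$ correspond to $r,r'$. Then $g_{pp'}$ preserves $\omega$, and $g_{pp'}-\mathrm{id}$ is periodic and small in $\mathcal K(p)\cap\mathcal K(p')$. This cone contains $z/\hbar$ whenever $\hbar$ makes an acute angle with both rays. When $\hbar$ is a unit vector on the bisector, it contains the ball of radius $\epsilon/\sqrt2$ about $z/\hbar$. By Lemma \ref{fourier}, every $k$ occurring in $g_{pp'}$ satisfies
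\begin{equation}\label{supp}
Z_z(k)\in\Delta,\qquad|Z_z(k)|\ge\epsilon|k|.
\end{equation}

Such classes generate a semigroup with finitely many elements of bounded height, where the height is the component of $Z_z(k)$ along the bisector. The maps attached to subsectors of $\Delta$ thus lie in one pronilpotent group, and they satisfy $g_{pp''}=g_{pp'}g_{p'p''}$. Modulo terms above a given height, such a map is trivial unless its subsector contains one of finitely many rays. So as a subsector shrinks to a ray $\ell$, its map converges coefficientwise to a symplectic map $S_z(\ell)$ supported on $\ell$. The ordered product of these is $g_{pp'}$.

The logarithm of $S_z(\ell)$ is a symplectic vector field without constant term. It is therefore Hamiltonian, and this defines the $c_z(k)$. The inequality in \eqref{supp} is preserved by adding classes on one ray. We have proved (1) and (4).

For the model at $\theta=0$ we have $\hat f(-y)=-\hat f(y)$. By uniqueness $f^{-p}(y)=-f^p(-y)$, whence $c_z(-k)=c_z(k)$.

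For (2), let $p,p'$ correspond to the boundary rays at $z_0$. For $z$ near $z_0$ and up to a given height, $S_z(\Delta)$ equals $g_{qq'}=g_{qp}\,g_{pp'}\,g_{p'q'}$ for generic $q,q'$ close to $p,p'$. All these maps are small in one open cone, so they lie in one pronilpotent group. Since $p$ is generic, each $k$ has $\re Z_y(k)\le0$ at some $y\in\mathcal K(p)$. This point lies in $\mathcal K(q)$ once $q$ is close to $p$. By Lemma \ref{fourier}, $g_{qp}$ is then trivial up to the given height, and the same holds for $g_{p'q'}$.

The numbers $c_z(k)$ depend only on the Joyce structure, by the last assertion of Proposition \ref{sum}. They are therefore well defined near all of $M_0$.
\end{proof}

Properties (1) and (2) say that the $c_z(k)$ form a continuous family of stability data in the sense of Kontsevich and Soibelman \cite{KS}. Properties (3) and (4) are the conditions at $\hbar=0$ in the Riemann-Hilbert problem of \cite{B1}. We make no claim about the condition at $\hbar=\infty$.

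\section{Conclusion and outlook}
The flows missing from higher rank isomonodromy exist, and they are determined by the moduli space of $\hbar$-connections on a single curve. By \eqref{rec}, each Taylor coefficient of the resulting metric can be computed from finitely many terms of the Voros series.

It remains open how far the structure continues away from $M_0$, and whether its singularities there are poles. One would also like to compare $M$ with the cotangent bundle of the space of higher complex structures \cite{FT}. We expect the constants $c_z(k)$ to be, up to normalisation, the rational Donaldson-Thomas invariants predicted by spectral networks \cite{GMN}, but we have not proved this.

Theorem \ref{unfold} makes no reference to a curve or a group. It should also apply to connections with poles, for instance on the moduli spaces of \cite{IK}, and so give higher rank versions of the examples in \cite{Moy}. We have not checked Definition \ref{conic} in those cases.

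\appendix
\section{The Cauchy problems}\label{a:CK}
We use the abstract Cauchy-Kovalevskaya theorem \cite{Nir,Nis}. Let $\mathcal B_\rho$, for $0<\rho\le\rho_0$, be Banach spaces with inclusions $\mathcal B_\rho\subset\mathcal B_{\rho'}$ of norm at most one when $\rho'<\rho$. Let $u_0\in\mathcal B_{\rho_0}$. Suppose that, for all $\rho'<\rho$, a map $\mathcal F$ sends the unit ball about $u_0$ in $\mathcal B_\rho$ holomorphically to $\mathcal B_{\rho'}$, with
\[
\|\mathcal F(u)-\mathcal F(u')\|_{\rho'}\le\frac{C\|u-u'\|_\rho}{\rho-\rho'},\qquad\|\mathcal F(u_0)\|_{\rho'}\le\frac C{\rho_0-\rho'}.
\]
Then $\partial_su=\mathcal F(u)$, $u(0)=u_0$, has a unique holomorphic solution in $\mathcal B_{\rho_0/2}$ for small $s$.

For \eqref{CK1}, centre the coordinates $w$ at $b_0$ and use the norms
\[
\|u\|_\rho=\sum_ke^{2\pi\rho|k|}\sup_{|w|<\rho,\ |\hbar|<\epsilon}|u_k(w,\hbar)|.
\]
These are algebra norms. Derivatives in $w$ and $\theta$ map $\mathcal B_\rho$ to $\mathcal B_{\rho'}$ with norm at most $C/(\rho-\rho')$. The operator $u\mapsto(u-u^0)/\hbar$ has norm at most $2/\epsilon$, by the Schwarz lemma. The multipliers $\delta_eR_i$ are bounded uniformly in $\rho$, so $A_s$ is a bounded linear function of the unknowns. Each term on the right of \eqref{CK1} therefore contains just one derivative of a bounded linear expression, and the hypotheses hold.

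For \eqref{CK2}, use supremum norms on polydiscs of radius $\rho$ in $\theta$, keeping the domain of $(w,\hbar)$ fixed. The right side of \eqref{CK2} is a bounded quadratic function of the matrix $q=\partial_\theta u$, namely
\[
\mathcal G(q)=-\hbar^{-1}(q-q^0)e-q\,q^0e.
\]
The theorem solves $\partial_sq=\partial_\theta\mathcal G(q)$. Then $u=u|_{s=0}+\int_0^s\mathcal G(q)\,ds$ satisfies $\partial_\theta u=q$, so it solves \eqref{CK2}.

\section{Existence of sectorial sums}\label{a:sum}
Take a model over an open set. By homogeneity we may set $\hbar=1$ and regard it as a flat connection over the points $y\in\mathcal C$ with $|y|$ large. Fix $N\ge1$. Define a new fibre coordinate $\vartheta$ by letting $y-\vartheta$ be the truncation of $\zeta^{\rm mod}$ after the term $\zeta_{N+1}$.

Write $\|u\|_\rho=\sum|u_k|e^{2\pi\rho|k|}$. In the coordinate $\vartheta$ the connection has the form \eqref{D} with
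\[
\|A(y)\|_{2\rho}=O(|y|^{-N-1})
\]
for some $\rho>0$. We look for a change of coordinate $\vartheta=\xi+\beta(y,\xi)$, with $\beta$ periodic, such that
\begin{equation}\label{conj}
\nabla_v\beta=A_v(y,\xi+\beta),\qquad\nabla_v=\partial_v+\delta_v,
\end{equation}
where $\delta_v$ now differentiates in $\xi$. The function $y-\xi$ will then be a first integral.

The domain $Rp+\mathcal K(p)$ is invariant under translation by $i\R p$. Put $\mu_k=Z_{ip}(k)$ and
\[
(Iu)_k(y)=\int_{\mp\infty}^0e^{\mu_kt}u_k(y+itp)\,dt,
\]
with lower limit $-\infty$ if $\re\mu_k\ge0$ and $+\infty$ otherwise. Then $\nabla_{ip}I=1$. The exponential has modulus at most one, so
\[
\|Iu(y)\|_\rho\le\int_\R\|u(y+itp)\|_\rho\,dt.
\]
On $Rp+\mathcal K(p)$ we have $\int_\R|y+itp|^{-N-1}dt=O(R^{-N})$.

Since $\|\cdot\|_\rho$ is an algebra norm, $\|e^{2\pi ik(\xi+\beta)}\|_\rho\le e^{2\pi|k|(\rho+\|\beta\|_\rho)}$. So on the ball $\|\beta\|_\rho\le\rho/2$, the map $\beta\mapsto A_{ip}(y,\xi+\beta)$ has norm and Lipschitz constant $O(|y|^{-N-1})$. For large $R$, the equation $\beta=IA_{ip}(y,\xi+\beta)$ is therefore a contraction on holomorphic functions with the norm $\sup_y\|\beta(y)\|_\rho$. Its solution is $O(R^{-N})$ on $Rp+\mathcal K(p)$, and satisfies \eqref{conj} for $v=ip$.

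For any other constant $v$, let $e_v$ be the difference of the two sides of \eqref{conj}. Flatness gives
\[
\nabla_{ip}e_v=(\partial_\vartheta A_{ip})\,e_v.
\]
By the Cauchy estimates, $\|e_v\|_{\rho/2}$ is bounded after increasing $R$. Its components with $\re\mu_k=0$ tend to zero along $y+itp$ as $t\to-\infty$, because those of $\beta$ do so locally uniformly in $y$. A solution of $\nabla_{ip}u=0$ with these two properties vanishes. Hence $e_v=I\big((\partial_\vartheta A_{ip})e_v\big)$, and the same contraction estimate gives $e_v=0$.

Let $f^p$ be the restriction of $y-\xi$ to $\{\theta=0\}$. The first integral $y-\xi$ changes by $-\gamma$ under $\theta\mapsto\theta+\gamma$, so $f^p\circ T_\gamma=f^p-\gamma$. On $Rp+\mathcal K(p)$, the map $f^p$ differs from the truncation of $\hat f$ by $O(R^{-N})$. For generic $p$ it is independent of $N$, by the uniqueness in Proposition \ref{sum}. It is therefore asymptotic to $\hat f$ in closed subcones.

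\end{document}
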